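# The limit law of the maximum likelihood estimator in deconvolution: the Groeneboom–Wellner conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Groeneboom and Wellner conjectured in 1992 that, in deconvolution with a decreasing noise density, the nonparametric maximum likelihood estimator of the distribution function has a cube-root Chernoff limit. We prove the conjecture for noise densities that are continuous on $[0,\infty)$. Apart from a moment condition, which cannot be dropped, the unknown distribution is arbitrary away from the point of interest. When the noise density has further jumps, we show that the conjecture is false in general, and we identify the correct limit as a coupled system of convex minorants. In particular, both limits that have been conjectured for uniform noise are false in general.

## 1. Introduction and results

We observe i.i.d. variables $Z_i=X_i+Y_i$, $i\le n$. Here $X_i\ge0$ has unknown distribution function $F_0$, and the independent noise $Y_i$ has known density $g$. Write $h_\mu=g*\mu$ for a measure $\mu$, and $h_0=h_{F_0}$.

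Van Es and Uh [6] derived limit laws for kernel estimators of $F_0(t)$ and $F_0(b)-F_0(a)$ under supersmooth noise, with confidence intervals in view. Such laws depend on a bandwidth and are centred at the mean of the estimator. The maximum likelihood estimator (MLE) $\hat F_n$ needs no bandwidth. It is any measurable maximizer of $\sum_i\log h_F(Z_i)$ over distributions $F$ on $[0,\infty)$. Its limit law has remained unknown even for the basic class of decreasing noise densities, which we treat here.

Let $g$ be decreasing on $[0,\infty)$, with jumps $c_j\neq0$ at $0=a_0<\dots<a_m$, so that $c_0=g(0)$. Let $\mathcal Z$ be Chernoff's variable, the location of the minimum of standard two-sided Brownian motion plus $t^2$. The conjecture ([12, Part II, Theorem 5.4]; see also [8]) is that, with $f_0=F_0'$,
$$n^{1/3}\{\hat F_n(t)-F_0(t)\}\Rightarrow\Big(\frac{4f_0(t)}{I(t)}\Big)^{1/3}\mathcal Z,\qquad I(t)=\sum_{j=0}^m\frac{c_j^2}{h_0(t+a_j)}.\tag{1}$$

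### Previous results

The limit (1) is known in two cases where the MLE is an explicit isotonic regression: exponential noise [13], and uniform noise on $[0,1]$ with $F_0(1)=1$ [5, 10]. For $m=0$, van Es, Jongbloed and van Zuijlen [4] obtained the same limit for a different, explicit estimator. Anevski [1] recently extended their result and still records (1) as a conjecture. For the MLE itself, global rates are known [2, 3]. Groeneboom [7, 9] proved Chernoff limits in related censoring models with absolutely continuous interval lengths.

For uniform noise with $F_0(1)<1$, Groeneboom and Jongbloed [10] identified an interaction term that should not be negligible. They conjectured that (1) holds with $1/I(t)$ replaced by $F_0(t)(1-F_0(t))$.

### New results

We use the following hypotheses.

**(H1)** The density $g$ vanishes on $(-\infty,0)$, is nonincreasing on $[0,\infty)$, and satisfies
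$$g(t)=\sum_jc_j1\{t\ge a_j\}+\int_0^t\gamma,$$
where $\gamma=0$ on $(-\infty,0)$. For each $\delta>0$ there is $C_\delta$ with $|\gamma(t)|\le C_\delta\, g((t-\delta)_+)$.

**(H2)** $EZ^q<\infty$ for some $q>2$.

The bound in (H1) holds if $g'$ is bounded between the jumps and either $g$ has compact support or $|g'(t+s)|\le C|g'(t)|$ for large $t$ and small $s>0$. Exponential, half-normal, triangular and uniform densities all qualify.

Call $t$ *regular* if $F_0$ is differentiable near $t$ and $f_0$ is continuous and positive at $t$.

**Theorem 1.** *Assume (H1), (H2) and $m=0$. Then (1) holds at every regular point. At distinct regular points $t_1,\dots,t_d$,*
$$\big(n^{1/3}\{\hat F_n(t_k)-F_0(t_k)\}\big)_{k\le d}\Rightarrow\Big(\{4f_0(t_k)h_0(t_k)/g(0)^2\}^{1/3}\mathcal Z_k\Big)_{k\le d},$$
*where the $\mathcal Z_k$ are independent copies of $\mathcal Z$.*

Elsewhere $F_0$ may have atoms, gaps, a singular part or unbounded support. The theorem also yields confidence intervals without tuning, by the device of [14]. Split the sample into six equal parts. The range of the six MLEs of $F_0(t)$, or of $F_0(b)-F_0(a)$, then has asymptotic coverage $31/32$.

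For several jumps, let $S=\operatorname{supp}F_0$ and $A=\{a_0,\dots,a_m\}$. Link $x,x'\in S$ if $x+A$ meets $x'+A$, and call the connected components *clusters*.

**(H3)** Either $m=0$, or $S$ is bounded and all clusters are finite.

For bounded $S$, this holds whenever the $a_j$ are commensurable, and hence whenever $m=1$.

Let $J$ be a positive definite $d\times d$ matrix and $f\in(0,\infty)^d$. Let $W$ be two-sided Brownian motion with covariance matrix $J$. A *solution of $\Sigma(J,f)$* is a process $(U,\Lambda)$, defined jointly with $W$, such that:

- each $U_k$ is nondecreasing and right-continuous, and each $\Lambda_k$ is continuous and nonnegative;
- the variables $u(t)=U(t)-tf$, $t\in\mathbb R$, form a tight family;
- for all $t$ and $k$,
$$\Lambda(t)=\Lambda(0)+W(t)-J\int_0^tu(s)\,ds,\qquad\int\Lambda_k\,dU_k=0.\tag{2}$$

**Theorem 2.** *Assume (H1)–(H3). Let $Q$ be a finite union of clusters, all of whose points are regular. For $x\in Q$ and $y\in Q+A$, let $\Gamma_{yx}$ be the jump of $g$ at $y-x$ (zero if there is none). Put*
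$$J=\Gamma^\top\operatorname{diag}(1/h_0(y))\,\Gamma,\qquad f=(f_0(x))_{x\in Q}.$$
*Then $J$ is positive definite, $\Sigma(J,f)$ has a unique solution, and*
$$\big(n^{1/3}\{\hat F_n(x)-F_0(x)\}\big)_{x\in Q}\Rightarrow U(0).$$

Since $J_{xx}=I(x)$, Lemma 5(c) below gives (1) whenever the cluster of $t$ is $\{t\}$. If $m=0$, then $J$ is diagonal and the coordinates of (2) decouple. Theorem 1 is therefore a special case of Theorem 2.

**Theorem 3.**

*(a) Let $g$ satisfy (H1), with $m\ge1$ and a moment of order $q>2$. Then (1) fails at a regular point of some compactly supported $F_0$.*

*(b) For uniform noise on $[0,1]$, both (1) and the conjecture of [10] fail for some $F_0$ with a continuous positive density on $[0,2]$.*

*(c) Without (H2), the limit (1) can fail even when $m=0$ and $F_0$ is uniform.*

We do not claim that the exponent $2$ in (H2) is optimal. For $m\geq 1$, the limit outside (H3) remains open.

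**Method.** The known obstacle to (1) is to show that the nonlocal terms in the likelihood equations are negligible. The approach of [8] uses integral equations whose solutions degenerate at the boundary. We show instead that $n^{1/3}(\hat F_n-F_0)$ tends *weakly* to zero, by a cutoff and commutator argument in the spirit of concentration-compactness [15]. The local rate then follows from a weighted energy estimate of Caccioppoli type. Coupled convex minorants, and the scheme of tightness plus uniqueness, appeared for competing risks in [11].

## 2. Preliminaries

Put $r=n^{1/3}$, $\hat h=h_{\hat F_n}$, $g_x=g(\cdot-x)$ and $\gamma_x=\gamma(\cdot-x)$. The function $\gamma$ is bounded and integrable. Let $P$ be the law of $Z$ and $P_n$ the empirical measure. The BV norm is the supremum norm plus the total variation. We set $0/0=0$, and expectations of suprema are outer expectations.

By (H1),
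$$h_F=TF,\qquad Tu:=\sum_jc_ju(\cdot-a_j)+\gamma*u,$$
and, for $x<x'$,
$$g_x-g_{x'}=\sum_jc_j1_{[x+a_j,\,x'+a_j)}+\int_x^{x'}\gamma_y\,dy.\tag{3}$$

An MLE exists: mass beyond the largest observation contributes nothing, and moving any other mass up to the next observation cannot decrease the likelihood. Differentiating towards point masses gives
$$D(x):=P_n(g_x/\hat h)\le1\quad(x\ge0),\qquad D=1\quad\hat F_n\text{-a.e.}\tag{4}$$
The equality follows from $\int D\,d\hat F_n=1$. As $g_x(z)=0$ for $z<x$,
$$\int(1+x)^q\,d\hat F_n=\int(1+x)^qD\,d\hat F_n\le P_n(1+Z)^q.\tag{5}$$

We use three standard facts. "Entropy" means the logarithm of the $L^2$ bracketing number at scale $\epsilon$.

**(E1)** For a measure of total mass $\lambda$, the functions of BV norm at most $V$ have entropy at most $CV\sqrt\lambda/\epsilon$ [16, Theorem 2.7.5].

**(E2)** If a class has $|f|\le M$, $Pf^2\le\delta^2$ and $L^2(P)$ entropy at most $w/\epsilon$, then [16, Lemma 3.4.2]
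$$E\sup_f|(P_n-P)f|\le C\Big\{\frac{\delta+\sqrt{w\delta}}{\sqrt n}+\frac{M(1+w/\delta)}n\Big\}.$$

**(E3)** If the square roots of a class of densities containing $h_0$ have entropy $O(1/\epsilon)$, an MLE over that class has Hellinger error $O_p(1/r)$ [17].

Let $\mathcal M_L$ be the set of positive measures on $[0,\infty)$ with $\int(1+x)^qd\mu\le L$.

**Lemma 1.** *For each Borel set $B$, the class $\{\sqrt{h_\mu}:\mu\in\mathcal M_L\}$ has $L^2(B,dz)$ entropy at most $\omega(B)/\epsilon$. Here $\omega$ is bounded, and $\omega(B)\to0$ as $P(B)\to0$ with $B\subset\{h_0>0\}$.*

*Proof.* Fix $\delta>0$ with $g(2\delta)>0$ and, if $m\ge1$, $\delta<a_1$. Let $I_k=[k\delta,(k+1)\delta)$ and $b_k=\sup_{I_k}h_\mu$. Monotonicity of $g$ and (H2) give $\sum_k(1+k)^qb_k\le CL$.

On $I_k$ write $h_\mu=h^-+h^+$, the contributions of $x<k\delta$ and of $x\ge k\delta$. On this cell $h^-$ is nonincreasing, and $e^{\kappa z}h^+$ is nondecreasing for $\kappa=\|\gamma\|_\infty/g(\delta)$. Let $H_i$ be the union of the $I_k$ with $2^i\le k+1<2^{i+1}$. By Cauchy–Schwarz, the BV norms of $\sqrt{h^\pm}$ on $H_i$ are at most
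$$C\sum_{I_k\subset H_i}\sqrt{b_k}\le V_i:=C_L2^{i(1-q)/2}.$$

Put $\sigma_i=V_i|B\cap H_i|^{1/2}$ and $\sigma=\sum_i\sigma_i^{2/3}$. Apply (E1) on $B\cap H_i$ at scale $\epsilon\sigma_i^{1/3}\sigma^{-1/2}$. A single bracket suffices for all large $i$, and the total entropy of $\sqrt{h^\pm}$ is at most $C\sigma^{3/2}/\epsilon$. The map $(a,b)\mapsto\sqrt{a^2+b^2}$ is monotone and Lipschitz on $[0,\infty)^2$, so we may take $\omega(B)=C\sigma^{3/2}$. Since $\sigma_i\le C_L2^{i(2-q)/2}$, both claims about $\omega$ follow, the second by dominated convergence. ∎

Let $\mathcal F_n$ be the set of distributions $F\in\mathcal M_L$ with $\|\sqrt{h_F}-\sqrt{h_0}\|_2\le L/r$. Take $L$ so large that $F_0\in\mathcal F_n$. By (5), Lemma 1 and (E3), $\liminf_n\Pr(\hat F_n\in\mathcal F_n)\to1$ as $L\to\infty$. We may therefore prove $O_p$ and $o_p$ statements on this event, with $L$ fixed.

Call a deterministic sequence or subsequence $F_n\in\mathcal F_n$ *admissible*. The operator $T$ is boundedly invertible on every $L^2(0,R)$. Indeed, in the norm $\|e^{-\lambda x}u\|_2$, the operator $T-c_0\mathrm{Id}$ has norm tending to zero as $\lambda\to\infty$. Since $h_F\le g(0)$, admissible sequences satisfy
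$$u_n:=r(F_n-F_0)\ \text{ is bounded in every }L^2(0,R).\tag{6}$$
In particular $F_n\to F_0$ weakly.

Weak convergence $F_n\to F_0$ has two consequences. First,
$$h_{F_n}(z_n)\to h_0(z)\quad\text{if }z_n\to z\text{ and no }z-a_j\text{ is an atom of }F_0.\tag{7}$$
Second, approximating $\gamma$ in $L^1$ by continuous functions of compact support gives
$$\|\gamma*(b\,d(F_n-F_0))\|_1\to0\quad\text{for bounded continuous }b.\tag{8}$$

**Lemma 2.** *There are open sets $G\supset Q$ and $\Omega\supset G+A$, with $S\setminus G$ countable and $P(\Omega)=1$, that have the following property. For compact $K\subset G$ and $K'\subset\Omega$ there is $C$ such that, for large $n$ and all $F\in\mathcal F_n$,*
$$g_x+|\gamma_x|\le Ch_F\quad(x\in K),\qquad h_F\ge\max(1/C,\,h_0/4)\quad\text{on }K'.\tag{9}$$

*Proof.* Let $\Omega_0$ be the set of $z$ such that $h_0(z)>0$ and no $z-a_j$ is an atom. Then $P(\Omega_0)=1$. By (7), each $z\in\Omega_0$ has a neighbourhood on which the second bound holds for all $F$ weakly close to $F_0$. Let $\Omega$ be the union of these neighbourhoods.

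Let $G_0$ be the set of two-sided accumulation points $x$ of $S$ such that no $x+a_i-a_j$ is an atom. Then $S\setminus G_0$ is countable and $Q\subset G_0$.

Take $x\in G_0$ and $\delta$ as in Lemma 1. Choose $\rho\in(0,\delta)$ such that $F_0$ charges both $(x-\delta,x-\rho)$ and $(x+\rho,x+\delta)$. All $F$ close to $F_0$ give these intervals mass bounded below. Using the first interval for $z<x+\delta$ and the second for $z\ge x+\delta$, we obtain
$$h_F(z)\ge c\,g((z-x-\rho)_+)\qquad(z\ge x-\rho).$$
By (H1), this gives the first bound in (9) at all points within $\rho/2$ of $x$. It also gives $x+A\subset\Omega_0$. Let $G$ be a union of sufficiently small neighbourhoods of the points of $G_0$, and conclude by compactness. ∎

**Lemma 3.** *Let $\Phi(z,s_1,s_2)$ be bounded by $M$ and $M$-Lipschitz in $(s_1,s_2)$. Let $\mathcal A_n$ be a set of functions of the form $\Phi(\cdot,\sqrt{h_\mu/h_0},\sqrt{h_\nu/h_0})$ with $\mu,\nu\in\mathcal M_L$.*

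*(a) $E\sup_{\mathcal A_n}|(P_n-P)f|\le C_{L,M}n^{-1/2}$.*

*(b) For each $\eta>0$ there is $\varepsilon=\varepsilon(\eta,L,M)>0$ with the following property. Suppose $Pf^2\le M^2/r^2$ on $\mathcal A_n$. Suppose also that $\sup_{\mathcal A_n}\|f\|_{BV(I)}\to0$ for every compact interval $I$ in some open set $\Omega'$ with $P(\Omega')>1-\varepsilon$. Then*
$$\limsup_n r^2E\sup_{\mathcal A_n}|(P_n-P)f|\le\eta.$$

*Proof.* By Lemma 1 and the Lipschitz property, $\{f1_B\}$ has $L^2(P)$ entropy at most $CM\omega(B)/\epsilon$. Thus (E2) gives (a).

For (b), choose a finite union $K\subset\Omega'$ of compact intervals with $P(K)>1-\varepsilon$, and put $B=\{h_0>0\}\setminus K$. By (E2) with $\delta=M/r$, a class of entropy $w/\epsilon$ contributes at most $C_M(\sqrt w+w)+o(1)$. For $\{f1_K\}$ we have $w\to0$ by (E1). For $\{f1_B\}$, the constant $w$ is small when $\varepsilon$ is small, by Lemma 1. ∎

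## 3. The rescaled error tends weakly to zero

Put
$$\tilde h=\max(\hat h,h_0/4),\quad\Delta=\hat h-h_0,\quad\tilde\Delta=\tilde h-h_0,\quad u_n=r(\hat F_n-F_0),\quad v_n=r\tilde\Delta/\sqrt{\tilde h}.$$
We use the same symbols when $\hat F_n$ is replaced by an admissible sequence. On $\mathcal F_n$ we have $\|v_n\|_2\le3L$.

**Proposition 4.** *Under (H1)–(H3), $\langle v_n,\xi\rangle\to0$ in probability for every $\xi\in L^2$. Moreover, the following functions tend to zero in probability, locally uniformly on the sets indicated:*

1. *$\gamma*u_n$, on $\mathbb R$;*
2. *$u_n$, on $\mathbb R\setminus S$;*
3. *$x\mapsto\int\gamma_xv_n/\sqrt{\tilde h}$, on $G$.*

*Proof.* **Step 1: weak limits.** Every admissible sequence has a subsequence along which $v_n\rightharpoonup v$ in $L^2$ and $u_n\rightharpoonup u$ in $L^2_{\rm loc}$. On $\{\hat h<h_0/4\}$ we have $\tilde\Delta^2/\tilde h=9h_0/4$, so
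$$\int\tilde\Delta=\|\tilde h-\hat h\|_1\le\frac1{9r^2}\int_{\{\hat h<h_0/4\}}v_n^2.\tag{10}$$
Since $Tu_n=r\Delta$ and $\sqrt{\tilde h}\to\sqrt{h_0}$ in $L^2$, it follows that
$$Tu=v\sqrt{h_0}.\tag{11}$$
If $x_n\to x\in G$, then
$$g_{x_n}/\sqrt{\tilde h}\to g_x/\sqrt{h_0},\qquad\gamma_{x_n}/\sqrt{\tilde h}\to\gamma_x/\sqrt{h_0}\qquad\text{in }L^2.\tag{12}$$
Indeed, these functions converge locally in measure, and by (9) they are dominated by $C\sqrt{h_0}$.

If $v=0$, then $u=0$, and assertions 1–3 hold along the subsequence. For assertion 2, note that $u_n$ is monotone on each component of $\mathbb R\setminus S$.

It therefore suffices to prove the first claim of the proposition. Given that claim, a failure of one of 1–3 would let us select sample points at which it fails, $\hat F_n\in\mathcal F_n$, and $\langle v_n,\xi\rangle\to0$ for a countable dense set of $\xi$. This contradicts the preceding paragraph.

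**Step 2: cutoffs.** For each $\varepsilon>0$ there are Lipschitz functions $\chi,\zeta:\mathbb R\to[0,1]$, compactly supported in $G$ and $\Omega$ respectively, such that
$$\zeta(x+a_j)=\chi(x)\quad(x\in S,\ 0\le j\le m),\qquad P\big((S+A)\setminus\operatorname{int}\{\zeta=1\}\big)<\varepsilon.\tag{13}$$
If $m=0$, take $\chi=\zeta$ equal to one near a sufficiently large compact subset of $G$.

If $m\ge1$, let $\theta$ be $0$ on $[0,1]$, $1$ on $[2,\infty)$, and linear in between. For a cluster $E$ and small $\delta$, the pair
$$\theta(\operatorname{dist}(\cdot,E)/\delta),\qquad\theta(\operatorname{dist}(\cdot,E+A)/\delta)$$
satisfies the identity in (13). The reason is that every point of the finite set $E+A-A$ within $2\delta$ of $S$ lies in $S$, and hence in $E$.

Choose such a $\delta$ for each of the countably many clusters meeting $S\setminus G$, so that the closed $2\delta$-neighbourhoods of the sets $E+A$ have total probability less than $\varepsilon$. Finitely many of the open $\delta$-neighbourhoods of these clusters cover the compact set $S\setminus G$. Let $(\chi_1,\zeta_1)$ be the product of the corresponding pairs. Then $S'=S\cap\operatorname{supp}\chi_1$ is a compact subset of $G$.

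Finally, multiply $\chi_1$ and $\zeta_1$ by cutoffs that are compactly supported in $G$ and $\Omega$ and equal to one near $S'$ and $S'+A$, respectively. This gives (13).

**Step 3: a localized likelihood inequality.** Define the commutator
$$e_n=g*(\chi\,du_n)-\zeta\,Tu_n.$$
By (9), $\hat h\ge h_0/4$ on $\operatorname{supp}\zeta$ for large $n$. The positive measure $\mu=\chi\,d\hat F_n+(1-\chi)\,dF_0$ therefore satisfies
$$h_\mu=\tilde h-(1-\zeta)\tilde\Delta+e_n/r.$$
By (4), $P_n(h_\mu/\tilde h)\le\int D\,d\mu\le\int h_\mu$. Equivalently,
$$-\int h_\mu\tilde\Delta/\tilde h\le-(P_n-P)(h_\mu/\tilde h).$$
Substitute the formula for $h_\mu$, multiply by $r^2$, and use (10):
$$\frac89\int(1-\zeta)v_n^2-\int\frac{e_nv_n}{\sqrt{\tilde h}}\le N_n:=r^2(P_n-P)\Big[\frac{(1-\zeta)\tilde\Delta}{\tilde h}-\frac{e_n}{r\tilde h}\Big].\tag{14}$$

**Step 4: the commutator is compact.** Put $b_j=\chi-\zeta(\cdot+a_j)$. This function is continuous, has compact support, and vanishes on $S$. The product rule gives
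$$e_n=\sum_jc_j(b_ju_n)(\cdot-a_j)+\big[\gamma*(\chi u_n)-g*(\chi'u_n)\big]-\zeta\,(\gamma*u_n).$$

Consider a subsequence as in Step 1. Off $S$, monotonicity and Helly's theorem give $u_n\to u$ strongly in $L^2_{\rm loc}$. Near $S$, $b_j$ is small. By (6), $b_ju_n\to b_ju$ strongly in $L^2$.

The bracket converges pointwise and is bounded by $C\min(h_0,\hat h)$, by (6) and (9). The last term converges pointwise and boundedly. The first and last terms are supported in a fixed compact subset of $\Omega$. Consequently
$$e_n/\sqrt{\tilde h}\to e/\sqrt{h_0}\ \text{ in }L^2,\qquad e=T(\chi u)-g*(\chi'u)-\zeta Tu.\tag{15}$$
In particular, $\|e_n/\sqrt{\tilde h}\|_2$ is bounded uniformly over $\mathcal F_n$ for large $n$.

**Step 5: $N_n$ is small.** Put $s_1^2=\hat h/h_0$. The first function in (14) is
$$(1-\zeta)\{1-1/\max(s_1^2,1/4)\},$$
and its $L^2(P)$ norm is at most $6L/r$. So it has the form required in Lemma 3, with $M$ *independent of the cutoffs*. It vanishes on $\{\zeta=1\}$. By (7)–(9), its BV norm tends to zero on compact intervals in $\Omega\setminus(S+A)$. By (13) and Lemma 3(b), its contribution is arbitrarily small if $\varepsilon$ is small.

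The second function $e_n/(r\tilde h)$ also has the required form, now with $M$ depending on the cutoffs. Take $s_2^2=g*(\chi\,d\hat F_n)/h_0$, which is bounded by (9) and may therefore be truncated. By Step 4, the $L^2(P)$ norm of this function is $O(1/r)$. With $\nu_n=d(\hat F_n-F_0)$, the total variation of $e_n/r$ is at most
$$\sum_j|c_j|\int|b_j|\,d\hat F_n+\|\gamma*(\chi\nu_n)\|_1+\|\gamma*\nu_n\|_1+\|\zeta'\Delta\|_1.$$
This tends to zero uniformly over $\mathcal F_n$, by weak convergence and (8). Also $1/\tilde h$ has bounded BV norm on compact intervals in $\Omega$. Lemma 3(b) with $\Omega'=\Omega$ shows that this contribution tends to zero.

Thus, for fixed $L$, we can make $\limsup_nE[|N_n|;\hat F_n\in\mathcal F_n]$ arbitrarily small by choosing $\varepsilon$ small.

**Step 6: linearizing $D$.** Let $k$ be $g_x$ or $\gamma_x$, with $x$ in a compact subset of $G$. By (9) and Lemma 3(a),
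$$P_n|k/\hat h-k/\tilde h|\le CP_n(\hat h<h_0/4)\le CP_n(\tilde\Delta/\tilde h)^2=O_p(n^{-1/2}).$$
Hence, uniformly in $x$,
$$\int k-P_n(k/\hat h)=\frac1r\int\frac{kv_n}{\sqrt{\tilde h}}-(P_n-P)(k/\tilde h)+O_p(n^{-1/2}).\tag{16}$$
For $k=g_x=h_{\delta_x}$, apply Lemma 3(a) with a larger $L$. This gives
$$\sup_{x\in\operatorname{supp}\chi}\Big|r(1-D(x))-\int g_xv_n/\sqrt{\tilde h}\Big|=o_p(1).\tag{17}$$

**Step 7: conclusion.** Suppose that $\|\xi\|_2=1$ and $\Pr(|\langle v_n,\xi\rangle|>\eta)>3\eta$ along a subsequence. Choose $L$ large, and then $\varepsilon$ small. By Steps 5 and 6, for each large $n$ in the subsequence we can select a sample point such that
$$\hat F_n\in\mathcal F_n,\qquad|\langle v_n,\xi\rangle|>\eta,\qquad N_n\le\eta^2/2,$$
and such that the left side of (17) tends to zero. Pass to weak limits $u,v$ of this deterministic sequence. Then $\|v\|_2\ge\eta$.

Put $\psi=1\{h_0>0\}v/\sqrt{h_0}$ and $\varphi(x)=\int g_x\psi$ for $x\in G$. By (3) and (9), $\varphi$ is locally absolutely continuous, with
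$$\varphi'(x)=-\sum_jc_j\psi(x+a_j)-\int\gamma_x\psi,\qquad\varphi'\in L^2_{\rm loc}(G).$$
By (11), (15) and Fubini's theorem,
$$-\int e_nv_n/\sqrt{\tilde h}\ \to\ -\int e\psi=\int u\,(\chi\varphi)'+\int\zeta v^2.\tag{18}$$

By (12) and (17), $r(1-D)\to\varphi$ uniformly on $\operatorname{supp}\chi$. So by (4), any compact interval in $\{\chi\varphi\ne0\}$ eventually has no $\hat F_n$-mass. Its interior then has no $F_0$-mass either. It follows that $u$ is a.e. constant on each component of $\{\chi\varphi\ne0\}$.

The function $(\chi\varphi)'$ integrates to zero over each such component and vanishes a.e. elsewhere. Hence $\int u(\chi\varphi)'=0$. Now (14), (18) and weak lower semicontinuity give
$$\tfrac89\eta^2\le\tfrac89\int(1-\zeta)v^2+\int\zeta v^2\le\tfrac12\eta^2,$$
a contradiction. ∎

## 4. The limit system

**Lemma 5.**

*(a) Two solutions of $\Sigma(J,f)$ with the same $W$ coincide almost surely. The law of a solution is unique, and $u$ is stationary.*

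*(b) Let $(U_n,\Lambda_n,W_n)$ be defined on intervals increasing to $\mathbb R$, with $U_n$ nondecreasing, $\Lambda_n\ge0$ and $\int\Lambda_{n,k}\,dU_{n,k}=0$. Suppose the first equation in (2) holds up to a locally uniform $o_p(1)$ error, $W_n\Rightarrow W$ locally uniformly, and*
$$\lim_{K\to\infty}\sup_t\limsup_n\Pr(|U_n(t)-tf|>K)=0.\tag{19}$$
*Then a solution exists and $U_n(0)\Rightarrow U(0)$.*

*(c) For $d=1$, $U(0)$ is distributed as $(4f/J)^{1/3}\mathcal Z$.*

*Proof.* (a) We first show that $\{\Lambda(t)\}$ is tight. For large $s$, tightness of $u$ gives $U_k(t+s)>U_k(t-s)$ with probability close to one, uniformly in $t$. On that event $\Lambda_k$ has a zero in $[t-s,t+s]$. By monotonicity, $u$ is controlled on this interval by its values at the endpoints. Equation (2) then bounds $\Lambda_k(t)$.

For two solutions put $\lambda=\Lambda-\bar\Lambda$, $w=U-\bar U$ and $p=\frac12\lambda^\top J^{-1}\lambda$. Then $\lambda'=-Jw$ and $p'=-\lambda\cdot w$. As measures,
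$$p''=w^\top Jw\,dt+\Lambda\cdot d\bar U+\bar\Lambda\cdot dU\ge0.$$
So $p$ is convex. A nonconstant convex function tends to infinity in at least one direction, whereas $\{p(t)\}$ is tight. Hence $p$ is a.s. constant and $w=0$. Then $\lambda$ is constant, and $\lambda_k$ vanishes on the support of $dU_k$, so $\lambda=0$.

Any two solutions can be coupled conditionally independently given $W$, so the law is unique. Stationarity follows because $(U(t+\cdot)-tf,\Lambda(t+\cdot))$ is a solution driven by $W(t+\cdot)-W(t)$. In particular, $U$ has no fixed discontinuities.

(b) By (19) and Helly's theorem, $U_n$ is tight in $L^1_{\rm loc}$. The argument in (a) shows that $\Lambda_n(0)$ is tight. Along a subsequence, in an almost sure representation, $U_n\to U$ at continuity points and $\Lambda_n\to\Lambda$ locally uniformly.

Both relations in (2) pass to the limit, and (19) with right-continuity gives tightness of $\{u(t)\}$. So the limit is a solution. By (a), its law does not depend on the subsequence, and $U$ is a.s. continuous at $0$.

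(c) Let $U$ be the right derivative of the greatest convex minorant of $W(t)/J+ft^2/2$. Let $\Lambda$ be $J$ times the gap between this function and its minorant. This is a solution. The stated law is the classical consequence of the switching relation and Brownian scaling [12]. ∎

## 5. Local rate and proof of Theorem 2

The next lemma is deterministic. We use the maximum norm on $\mathbb R^d$.

**Lemma 6.** *Given $d$ and $c\in(0,1]$, there are $\varepsilon,C>0$ with the following property. Let $1\le K\le R$, and suppose that on $[-R,R]$:*

- *$du_k=dU_k-f_k(t)\,dt$, with $U_k$ nondecreasing and right-continuous, and $c\le f_k\le1/c$;*
- *$\Lambda_k\ge0$ and $\int\Lambda_k\,dU_k=0$;*
- *$\Lambda(t)=\Lambda(0)+W(t)-\int_0^tJ(s)u(s)\,ds$, with $J(s)\ge c\,\mathrm{Id}$ bounded and measurable;*
- *$|W(t)|\le K(1+|t|)$, $|u|\le\varepsilon R$ and $|\Lambda|\le R^2/c$.*

*Then $|u(0)|\le CK$.*

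*Proof.* Let $\ell\ge1$ be the least number such that $|u|\le c\rho/3$ on $[-R,R]$, where $\rho(t)=\ell+|t|$. Then
$$d(\rho^{-3}u_k)=\rho^{-3}dU_k+\{(\rho^{-3})'u_k-\rho^{-3}f_k\}\,dt,$$
and the term in braces is nonpositive. Hence $\int\Lambda\cdot d(\rho^{-3}u)\le0$.

Integrate by parts the contribution of the absolutely continuous function $\Lambda-W$. The boundary terms are at most $C\varepsilon$, so
$$c\int\rho^{-3}|u|^2\le C\varepsilon+\sum_k\int|W_k|\,|d(\rho^{-3}u_k)|.$$
By monotonicity of $U_k$, the variation of $u_k$ on $[-t,t]$ is at most $C(\ell+t)$. Summing over the dyadic ranges of $\rho$ gives
$$c\int\rho^{-3}|u|^2\le C\varepsilon+CK/\ell.\tag{20}$$

Suppose $\ell>1$. Then there are $t_*$ and $k$ with $|u_k(t_*)|\ge c\rho_*/6$, where $\rho_*=\rho(t_*)$. If $\varepsilon\le c/12$, this forces $\rho_*\le R/2$. Since $du_k\ge-dt/c$, we have $|u_k|\ge c\rho_*/12$ on an interval of length $c^2\rho_*/12$ on one side of $t_*$. That interval lies in $[-R,R]$, and $\rho\le2\rho_*$ on it.

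The left side of (20) is therefore at least a positive constant depending only on $c$. For small $\varepsilon$, this gives $\ell\le CK$. In either case, $|u(0)|\le c\ell/3\le CK$. ∎

**Proof of Theorem 2.** The rows of $\Gamma$ indexed by $Q$ form a triangular matrix with diagonal $c_0$. So $\Gamma$ is injective and $J$ is positive definite.

For $y\in Q+A$, each point $y-a_j$ lies in $Q$ or outside $S$. Choose $\delta$ so small that:

- the closed $\delta$-neighbourhoods of $Q$ and $Q+A$ lie in $G$ and $\Omega$;
- $f_0$ is bounded above and away from zero on the former;
- the points $y-a_j\notin S$ have distance greater than $\delta$ from $S$.

For $x\in Q$ and $|t|\le r\delta$, define the coordinates
$$U_{n,x}(t)=r\{\hat F_n(x+t/r)-F_0(x)\},\qquad \bar u_x(t)=u_n(x+t/r),\qquad\Lambda_{n,x}(t)=r^2\{1-D(x+t/r)\}.$$
By (4), $0\le\Lambda_{n,x}\le r^2$ and $\int\Lambda_{n,x}\,dU_{n,x}=0$.

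Put $B_y(t)=r^2(P_n-P)[y,y+t/r)$, with the usual sign convention for $t<0$, and $\beta(x)=P_n(\gamma_x/\hat h)-\int\gamma$. By (3),
$$\Lambda_{n,x}(t)-\Lambda_{n,x}(0)=\sum_y\Gamma_{yx}\int_0^t\frac{dB_y(s)-r\Delta(y+s/r)\,ds}{\hat h(y+s/r)}+\int_0^tr\beta(x+s/r)\,ds.\tag{21}$$
By assertions 1 and 2 of Proposition 4,
$$r\Delta(y+s/r)=Tu_n(y+s/r)=(\Gamma\bar u(s))_y+o_p(1),$$
uniformly in $|s|\le r\delta$.

The last integral in (21) is $o_p(1)(1+|t|)$, uniformly in $t$. To see this, apply (16) with $k=\gamma_{x+s/r}$. The first and third terms on its right side contribute $o_p(1)|t|$, by assertion 3 of Proposition 4. Let $\epsilon_n(s)$ be $r$ times the second term. By (9), Lemma 3(a) applies for each fixed $s$ with the same $M$. So $E[|\epsilon_n(s)|;\hat F_n\in\mathcal F_n]\le Cn^{-1/6}$, and
$$\sup_t\frac1{1+|t|}\Big|\int_0^t\epsilon_n\Big|\le\int_{-r\delta}^{r\delta}\frac{|\epsilon_n(s)|}{1+|s|}\,ds=O_p(n^{-1/6}\log n).$$

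Thus (21) becomes
$$\Lambda_n(t)=\Lambda_n(0)+W_n(t)-\int_0^tJ_n(s)\bar u(s)\,ds,\tag{22}$$
where $J_n(s)=\Gamma^\top\operatorname{diag}(1/\hat h(y+s/r))\,\Gamma$ and
$$W_{n,x}(t)=\sum_y\Gamma_{yx}\int_0^t\frac{dB_y(s)}{\hat h(y+s/r)}+o_p(1)(1+|t|).$$
Since $\hat h\le g(0)$, the matrices $J_n(s)$ are uniformly positive definite.

We use two standard properties of the local empirical process [16, §§2.11, 2.14]. The $B_y$ converge jointly to independent two-sided Brownian motions with variances $h_0(y)$. Also,
$$E\sup_{|t|\le s}|B_y(t_1+t)-B_y(t_1)|\le C\sqrt s\quad\text{for all }t_1.\tag{23}$$

The functions $1/\hat h(y+\cdot/r)$ have bounded BV norm on $[-r\delta,r\delta]$. On fixed compact intervals they converge to $1/h_0(y)$ in BV norm, because no $y-a_j$ is an atom. Thus $J_n\to J$ locally uniformly in probability. Integration by parts gives $W_n\Rightarrow W$, where $W$ has covariance matrix $J$.

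Integration by parts and dyadic summation of (23) also show that
$$K_n(t_1)=\sup_{|t|\le r\delta/2}\frac{|W_n(t_1+t)-W_n(t_1)|}{1+|t|}$$
satisfies $\limsup_n\Pr(K_n(t_1)>K)\le C/K$, with $C$ independent of $t_1$.

Apply Lemma 6 to (22), recentred at $t_1$, with $R=r\delta/2$. The condition $|\bar u|\le\varepsilon R$ holds with probability tending to one, because $\hat F_n\to F_0$ uniformly near $Q$. We obtain $|\bar u(t_1)|\le C(1+K_n(t_1))$ with probability tending to one.

Since $\bar u(t)=U_n(t)-tf+o(1)$ locally uniformly, (19) follows. By monotonicity, $\bar u$ is locally bounded in probability. We may therefore replace $J_n$ by $J$ in (22), at a locally uniform $o_p(1)$ cost. Lemma 5 completes the proof. ∎

## 6. Proof of Theorem 3

**(a)** Let $S$ consist of two short intervals of equal length, centred at $t_0>0$ and $t_0+a_m$. The clusters are then the pairs $\{x,x+a_m\}$. For $Q=\{t_0,t_0+a_m\}$,
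$$J_{12}=c_0c_m/h_0(t_0+a_m)\ne0.$$
Take continuous densities on $S$, indexed by $b\to\infty$, with $f_0(t_0)=f_1>0$ fixed and $f_0(t_0+a_m)=b$. Choose them to converge in $L^1$ to a density that is positive in the interior of $S$. Then $J=J^{(b)}$ converges to a positive definite matrix $J^\infty$ with $J^\infty_{12}\ne0$. Let $(U,\Lambda)$ solve $\Sigma(J,(f_1,b))$.

Suppose (1) holds at $t_0$ along a sequence $b\to\infty$. By Theorem 2 and stationarity,
$$\sup_{b,t}E|u_1(t)|<\infty.\tag{24}$$
Put $V(t)=W_2(t)-J_{21}\int_0^tu_1$. By (24) and monotonicity of $U_1$, these processes are tight in the locally uniform topology. Also $\sup_t|V(t)|/(1+|t|^{3/2})=O_p(1)$.

Suppose $\Lambda_2(t)>0$. The component of $\{\Lambda_2>0\}$ containing $t$ is bounded, and $U_2$ is constant on it. There, the function
$$s\mapsto\Lambda_2(s)-V(s)-\tfrac12J_{22}b(s-t)^2$$
is affine. Comparing its value at $t$ with its values at the endpoints gives
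$$\Lambda_2(t)\le\sup_s\{V(t)-V(s)-\tfrac12J_{22}b(s-t)^2\}.$$
Hence $\Lambda_2\to0$ locally uniformly in probability.

Subtract $J_{12}/J_{22}$ times the second coordinate of (2) from the first. We obtain
$$\Lambda_1(t)=\Lambda_1(0)+W^*(t)-J^*\int_0^tu_1+o_p(1),\qquad J^*=J^\infty_{11}-\frac{(J^\infty_{12})^2}{J^\infty_{22}},$$
where $W^*$ converges to Brownian motion with variance $J^*$. By Lemma 5, $U_1(0)\Rightarrow(4f_1/J^*)^{1/3}\mathcal Z$. But (1) gives the limit $(4f_1/J_{11}^\infty)^{1/3}\mathcal Z$, and $J^*<J^\infty_{11}$. So (1) fails for all large $b$.

**(b)** Use the same construction with $S=[0,2]$, $Q=\{1/2,3/2\}$ and positive densities. The proof of (a) shows that (1) fails for large $b$.

Suppose the conjecture of [10] holds at both points along a sequence $b\to\infty$. Then (24) holds again. Rescale by
$$U^\circ(t)=b^{-1/3}U_2(b^{-2/3}t),\qquad\Lambda^\circ(t)=b^{1/3}\Lambda_2(b^{-2/3}t),\qquad V^\circ(t)=b^{1/3}V(b^{-2/3}t).$$
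These satisfy the scalar equations (2), with coefficient $J_{22}$, slope $f=1$ and driving process $V^\circ$. By (24), $V^\circ$ equals a Brownian motion of variance $J_{22}$ plus $o_p(1)(1+|t|^{3/2})$.

Let $\alpha$ be the last zero of $\Lambda^\circ$ in $(-\infty,0]$. Then $U^\circ\ge U^\circ(0)$ on $(\alpha,1]$. From $\Lambda^\circ(1)\ge0$ we get
$$U^\circ(0)\le\sup_{s\le0}\Big\{\frac{V^\circ(1)-V^\circ(s)}{J_{22}(1-s)}+\frac{1+s}2\Big\}=O_p(1).$$
The lower bound is symmetric, and stationarity gives (19). By Lemma 5,
$$b^{-1/3}U_2(0)\Rightarrow(4/J^\infty_{22})^{1/3}\mathcal Z.$$
Let $p_1<p_2$ be the limits of $F_0(1/2)$ and $F_0(3/2)$. Then
$$J^\infty_{22}=\frac1{p_2-p_1}+\frac1{1-p_2}>\frac1{p_2(1-p_2)}.$$
This contradicts the conjectured constant at $3/2$.

**(c)** Let $F_0$ be uniform on $[0,1]$ and
$$g(x)=\sum_{k\ge1}2^{-k}\lambda_ke^{-\lambda_kx},\qquad1=\lambda_1>\lambda_2>\cdots>0.$$
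Since $|g'|\le g$, (H1) holds with $m=0$. As $g$ is strictly decreasing, the MLE is supported on the observations. The matrix $(g(Z_i-Z_j))$ is triangular after ordering, with positive diagonal. By strict concavity, the weights of the MLE are unique and depend continuously on such matrices.

Suppose $\lambda_1,\dots,\lambda_k$ have been chosen, and let $g^{(k)}$ be the normalized sum of the first $k$ terms. Let $N\sim\operatorname{Bin}(n,1-2^{-k})$ count the observations whose noise comes from these terms.

Fix $n$ and let $\lambda_{k+1}\to0$. In probability, and uniformly in the later $\lambda$'s, the other observations tend to infinity and move infinitely far apart. The matrix becomes block diagonal, with one singleton block for each of them. Therefore
$$\hat F_n(1/2)\to(N/n)\,\hat F^{(k)}_N(1/2),$$
where $\hat F_N^{(k)}$ is the MLE for $g^{(k)}$ based on the $N$ observations.

By Theorem 1, the right side tends in probability to $(1-2^{-k})/2$ as $n\to\infty$. We can therefore choose $n_k\ge8^kk^3$, and then $\lambda_{k+1}$, such that
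$$\Pr\{\hat F_{n_k}(1/2)<1/2-2^{-k-2}\}>1-1/k$$
for all later choices. For the resulting $g$, $n_k^{1/3}\{\hat F_{n_k}(1/2)-F_0(1/2)\}\to-\infty$ in probability. ∎
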